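\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\G{\mathbb G}
\def\A{\mathbb A}
\def\B{\mathbb B}
\def\D{\mathbb D}
\def\R{\mathcal R}
\def\Q{\mathcal Q}
\def\M{\mathfrak M}
\def\d{\delta}
\def\ep{\epsilon}

\begin{document}
\title{Pointwise convergence without commutativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37A30; Secondary: 37A46, 11B30}
\keywords{Multiple ergodic averages, nilpotent groups, pointwise convergence, box norms}

\begin{abstract}
Let $T$ and $S$ be measure preserving transformations generating a nilpotent group of step two, and let $p$ be a nonlinear integral polynomial. We prove that for all bounded $f$ and $g$ the averages
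$$\frac1N\sum_{n=1}^N f(T^nx)\,g(S^{p(n)}x)$$
converge almost everywhere. The same holds in every step if $S$ commutes with its conjugates. To our knowledge, these are the first cases of the Furstenberg--Bergelson--Leibman conjecture for general systems with more than one function and non-commuting transformations.
\end{abstract}

\maketitle

\section{Introduction}

This section explains the problem, states the results and lists what remains open. Throughout, $T$ and $S$ are invertible measure preserving transformations of a probability space $(X,\mu)$. A polynomial $p$ is {\em integral} if $p(\Z)\subseteq\Z$. We write
\begin{equation}\label{AN}
A_N(f,g)(x)=\frac1N\sum_{n=1}^N f(T^nx)\,g(S^{p(n)}x).
\end{equation}

\subsection{Motivation}\
\medskip

Leibman showed that multiple recurrence survives when commutativity is weakened to nilpotency \cite{L94,L98}. It can fail for solvable groups \cite{BL}. Huang, Shao and Ye \cite{HSY} found that one linear iterate combined with nonlinear ones behaves better. For any two minimal homeomorphisms $T,S$ of a compact metric space, and any nonlinear $p$ with $p(0)=0$, the points $T^nx$ and $S^{p(n)}x$ return simultaneously near a generic $x$. Their work was prompted by a theorem of Frantzikinakis and Host \cite{FH}: the averages \eqref{AN} converge in $L^2$ if $T$ has zero entropy and $\deg p\ge2$. By Walsh's theorem \cite{W} they also converge in $L^2$ if $\langle T,S\rangle$ is nilpotent.

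None of these results gives the frequency with which an individual point returns. That is a question about almost everywhere convergence. The Furstenberg--Bergelson--Leibman conjecture \cite[Section 5.5]{BL} predicts such convergence for all polynomial multiple averages of a nilpotent group action.

For a single transformation, Bourgain treated one polynomial iterate \cite{B89} and two linear iterates \cite{B90}. Krause, Mirek and Tao \cite{KMT} proved that \eqref{AN} converges almost everywhere when $T=S$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} extended this to any number of commuting transformations and polynomials of distinct degrees. The only non-commutative case recorded in \cite{KMPWW} is the theorem of Ionescu, Magyar, Mirek and Szarek \cite{IMMS}, which concerns one function and groups of step two.

\subsection{Main results}\
\medskip

We say that $(T,S)$ satisfies {\em condition} (N) if $\langle T,S\rangle$ is nilpotent and $S$ commutes with $T^hST^{-h}$ for every $h\in\Z$. Every pair generating a nilpotent group of step at most two satisfies (N), since $T^hST^{-h}$ then differs from $S$ by a central element. The condition also allows groups of every step (see Subsection \ref{ss-group}).

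Let $\mathcal K_{\rm rat}(T)$ be the closed span in $L^2(\mu)$ of the eigenfunctions of $T$ whose eigenvalues are roots of unity.

\begin{thm}\label{main}
Let $(T,S)$ satisfy {\rm(N)}, let $p$ be an integral polynomial with $\deg p\ge2$, and let $f,g\in L^\infty(\mu)$. Then $A_N(f,g)$ converges almost everywhere. The limit is zero if $f\perp\mathcal K_{\rm rat}(T)$ or $g\perp\mathcal K_{\rm rat}(S)$.
\end{thm}

No assumption is made on entropy, mixing or ergodicity. In step two, the $L^2$ limits for polynomials of distinct degrees were studied by Koutsogiannis, Kuca and Sun \cite{KKS}, and there we claim only the pointwise convergence as new.

\begin{cor}
If in addition $T$ and $S$ are totally ergodic, then $A_N(f,g)\to\int f\,d\mu\int g\,d\mu$ almost everywhere.
\end{cor}

The next corollary concerns the return times considered in \cite{HSY}.

\begin{cor}\label{rec}
Let $(T,S)$ satisfy {\rm(N)}, let $p$ be a nonlinear integral polynomial with $p(0)=0$, and let $U\subseteq X$ be measurable. For almost every $x\in U$ the set
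$$\{n\in\mathbb N: T^nx\in U,\ S^{p(n)}x\in U\}$$
has a density, and this density is positive.
\end{cor}

On a compact metric space we may apply this to a countable base. Thus almost every point returns simultaneously to each of its neighbourhoods with positive lower density.

\subsection{More about main results}\
\medskip

We deduce Theorem \ref{main} from an inequality of Weyl type. Let $\T=\mathbb R/\Z$ and $e(\xi)=e^{2\pi i\xi}$, and let $\|\xi\|$ be the distance from $\xi$ to $\Z$. Define the major arcs
$$\M(D,M)=\{\xi\in\T:\|\xi-a/q\|\le D/M\text{ for some }a\in\Z,\ 1\le q\le D\}.$$
Put $Tf=f\circ T$. For a bounded Borel function $m$ on $\T$, the spectral theorem defines an operator $m(T)$, with $m(\xi)=e(\xi)$ corresponding to $T$.

\begin{thm}\label{weyl}
Let $(T,S)$ satisfy {\rm(N)} and let $p\in\Z[n]$ have degree $d\ge2$. There are $c,C>0$, depending only on $p$ and on the step, with the following property. Let $t\ge1$, $N\ge2^t$ and $F,G\in L^2(\mu)$. If
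$$1_{\M(2^t,N)}(T)F=0\quad\text{or}\quad 1_{\M(2^t,N^d)}(S)G=0,$$
then
$$\|A_N(F,G)\|_1\le C\exp(-t^c)\|F\|_2\|G\|_2 .$$
\end{thm}

For commuting transformations a power saving is known \cite{KMT,KMPWW}. Our saving is weaker, so the passage to Theorem \ref{main} is arranged to lose only powers of $t$. It does not use the Ionescu--Wainger multiplier theorem.

\subsection{Ideas of the proofs}\
\medskip

Take $p(n)=n^2$ and $TST^{-1}=SR$ with $R$ central. Since the iterate of $T$ is linear, one application of the Cauchy--Schwarz inequality removes $T$. What remains, for each $|h|<N$, is an average along $S^{n^2}$ and $(SR^h)^{(n+h)^2}$, and these transformations commute.

The two polynomials have the same degree, so \cite{KMPWW} does not apply. Instead, theorems of Kravitz, Kuca and Leng \cite{KKL}, averaged over $h$, give control by a box norm in the directions $S$ and $R$. We then remove the directions $R$ one at a time. This is a variant of the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}, and it uses the dual--difference interchange of Peluse and Prendiville \cite{PP}. By the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, the function $g$ may now be replaced by a nilsequence on each $S$-orbit.

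Next we use the fact that a sequence $\psi(n^2)$, with $\psi$ a nilsequence, determines its origin $n=0$ unless it is essentially periodic. So if $f$ correlates with such sequences from many origins on one $T$-orbit, then $f$ has a large Fourier coefficient on a major arc. The proof combines Leng's equidistribution theorem \cite{Leng} with a $TT^*$ argument in the spirit of Stein and Wainger \cite{SW}. To reach $L^2$ functions we iterate the averaging operator until its kernel is bounded.

The last section follows the division into high and low frequencies in \cite{KMT}, including the use of a vector-valued extension of a single operator. It also uses Bourgain's chaining argument \cite{B89}.

\subsection{Some conjectures}\
\medskip

We do not settle the following three statements.

\begin{conj}
Theorem \ref{main} holds whenever $\langle T,S\rangle$ is nilpotent.
\end{conj}

\begin{conj}
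Theorem \ref{main} holds whenever $S$ commutes with every $T^hST^{-h}$, for instance for actions of $\Z\wr\Z$ with $S$ the lamp generator.
\end{conj}

\begin{conj}
The convergence in the theorem of Frantzikinakis and Host \cite{FH} holds almost everywhere.
\end{conj}

\subsection*{Organization of the paper}
Section 2 contains notation and quoted results. Sections 3--5 provide the three tools: a kernel bound, control by a Gowers norm along $S$, and the passage from nilsequences to major arcs. Theorem \ref{weyl} is proved in Section 6, and Theorem \ref{main} in Section 7. The appendix transfers a theorem of \cite{KKL} to finite groups.

\section{Preliminaries}

\subsection{Notation}\
\medskip

Until Subsection \ref{ss-end} we assume that
$$p(n)=\alpha n^d+\alpha'n^{d-1}+\cdots\in\Z[n],\qquad d\ge2,\quad \alpha\neq0,\quad p(0)=0.$$
A constant term can be absorbed into the second function. We write $[N]=\{1,\dots,N\}$ and $[\pm N]=\{-N,\dots,N\}$. The symbol $\E$ denotes an average, and
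$$I_h=\{n\in[N]:n+h\in[N]\}.$$

Implied constants, and the constant $C$, may depend on $p$, on the step and on fixed degrees. We always have $0<\d\le1/10$ and $D\ge10$. The symbol $D'$ denotes a quantity of the form $\exp((\log D)^C)$. Both $C$ and $D'$ may change from line to line.

\subsection{The group}\label{ss-group}\
\medskip

Under (N), the conjugates of $S$ generate an abelian normal subgroup. Write it additively and let $\tau$ be conjugation by $T$. Then $(\tau-1)^{r+1}=0$ for some $r\ge1$.

Let $e_0,\dots,e_r$ be the standard basis of $\Z^{r+1}$. Put $\tau e_j=e_j+e_{j+1}$, where $e_{r+1}=0$, and $\G=\Z^{r+1}\rtimes_\tau\Z$. Sending $e_j$ to $(\tau-1)^jS$ defines an action of $\G$ on $X$. Conversely, every action of $\G$ satisfies (N). On $\G$ itself, left multiplication is given by
$$S(a,i)=(a+e_0,i),\qquad T(a,i)=(\tau a,i+1).$$
We put $s_h=\tau^he_0=\sum_j\binom hje_j$, so that $T^hST^{-h}(a,i)=(a+s_h,i)$.

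Fix $N$ and set
$$\mathsf B(C)=\{(a,i):|i|\le CN,\ |a_j|\le CN^{d+j}\text{ for all }j\},\qquad V=N\prod_{j=0}^rN^{d+j}.$$
A function on $\G$ is {\em local} if it is supported in $\mathsf B(C)$ with $C=O(1)$. Composition with $T^{\pm n}$ or $S^{\pm p(n)}$, $n\in[N]$, preserves locality. Norms and inner products on $\G$ refer to counting measure divided by $V$.

The orbits of $T$ and $S$ in $\G$ are called {\em $T$-lines} and {\em $S$-lines}. They are parametrized by $i$ and by $a_0$ respectively. The box $\mathsf B(C)$ meets $O(V/N)$ $T$-lines and $O(V/N^d)$ $S$-lines. It meets each of them in $O(1)$ intervals.

\subsection{Polynomial phases}\
\medskip

A real polynomial $P=\sum_jP_jn^j$ is {\em $(D,M)$-major} if there is $1\le q\le D$ with $\|qP_j\|\le DM^{-j}$ for all $j\ge1$. Up to replacing $D$ by $D^C$, this property is preserved by sums and by translations of size $O(M)$. The following facts are due to Weyl and Vinogradov; see \cite[Section 4]{GT}.

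\begin{lem}\label{WV}
Let $P$ have bounded degree and let $N\ge D^C$.
\begin{enumerate}
\item If $|\sum_{n\in I}e(P(n))|\ge N/D$ for an interval $I\subseteq[N]$, then $P$ is $(D^C,N)$-major.
\item Let $M\ge N$. If $\|P(h)\|\le D/M$ for at least $N/D$ integers $|h|\le N$, then there is $1\le q\le D^C$ with $\|qP_j\|\le D^CM^{-1}N^{-j}$ for all $j\ge1$.
\end{enumerate}
\end{lem}

\subsection{Box norms}\
\medskip

Let $\A$ be a finite abelian group. For $u:\A\to\mathbb C$ put $\Delta_ku(a)=u(a+k)\overline{u(a)}$ and $\Delta_{\mathbf k}=\Delta_{k_1}\cdots\Delta_{k_s}$. For multisets $E_1,\dots,E_s$ in $\A$ define
$$\|u\|_{E_1,\dots,E_s}^{2^s}=\E_{a\in\A}\,\E_{k_j,k_j'\in E_j}\,\Delta_{k_1-k_1'}\cdots\Delta_{k_s-k_s'}u(a).$$
We write $E^m$ for $m$ copies of $E$. This is a translation invariant seminorm, symmetric in the $E_j$. It does not decrease when a further $E_j$ is added. For $s\ge2$ we have
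\begin{equation}\label{ind}
\|u\|_{E_1,\dots,E_s}^{2^s}=\E_{k,k'\in E_1}\|\Delta_{k-k'}u\|_{E_2,\dots,E_s}^{2^{s-1}}.
\end{equation}

Suppose that $E_1$ lies in a subgroup $\B$, and that two independent elements of $E_1$ coincide with probability at most $K/|\B|$. Then $k-k'$ takes each value with probability at most $K/|\B|$, and \eqref{ind} gives
\begin{equation}\label{cmp}
\|u\|_{E_1,E_2,\dots,E_s}^{2^s}\le K\|u\|_{\B,E_2,\dots,E_s}^{2^s}.
\end{equation}
If $|c_j|\le1$ and $c_j$ does not depend on $k_j$, repeated use of the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\Big|\E_{\mathbf k}\Phi(\mathbf k)\prod_{j=1}^sc_j(\mathbf k)\Big|^{2^s}\le\E_{\mathbf k^0,\mathbf k^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Phi(\mathbf k^\omega).
\end{equation}
Here $\mathcal C$ is complex conjugation and $\mathbf k^\omega=(k_1^{\omega_1},\dots,k_s^{\omega_s})$.

We need two theorems of Kravitz, Kuca and Leng. The first is deduced from \cite[Theorem 1.6]{KKL} in the appendix.

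\begin{thm}\label{K1}
There is $m=m(d)$ with the following property. Let $P_j(n)=\sum_{i=0}^dn^i\beta_{j,i}$ for $j=1,2$, with arbitrary $\beta_{j,i}\in\A$. Let $1\le l\le d$ and suppose that $\beta_{1,i}=\beta_{2,i}$ for $i>l$. If $|b|,|u|,|g|\le1$, $K\ge\d^{-C}$ and
$$|\E_{a\in\A}\E_{n\in[K]}\,b(a)\,u(a+P_1(n))\,g(a+P_2(n))|\ge\d,$$
then $\|u\|_{E^m,E'^m}\ge\d^C$, where $E=\beta_{1,d}[\pm K^d]$ and $E'=(\beta_{1,l}-\beta_{2,l})[\pm K^l]$.
\end{thm}

The second is their general concatenation theorem \cite[Section 6]{KKL}.

\begin{thm}\label{K2}
Let $m\ge1$ and let $l$ be a power of $2$. There are $k$ and $C$, depending only on $m$ and $l$, with the following property. If $(E_h)_{h\in I}$ is a finite family of multisets in $\A$, $|u|\le1$ and $\E_{h\in I}\|u\|_{E_h^m}\ge\d$, then
$$\E_{h_1,\dots,h_k\in I}\|u\|_{(E_J^m)_J}\ge\d^C.$$
Here $J$ runs over the $l$-element subsets of $[k]$, and $E_J=\sum_{j\in J}E_{h_j}$.
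\end{thm}

\subsection{Nilsequences}\
\medskip

We use the terminology of \cite[Section 2]{Leng}. A {\em $D$-nilsequence} is a sequence $\psi(z)=\Psi(\mathsf g(z)\Lambda)$, where $\mathsf g$ is a polynomial sequence on a filtered nilmanifold $\mathsf G/\Lambda$ of bounded degree. We require dimension at most $\log D$, complexity at most $D$, and $\|\Psi\|_{\rm Lip}\le D$. The {\em step} $\sigma$ is that of $\mathsf G$. Vertical frequencies refer to the $\sigma$-th term of the lower central series.

The following facts hold for $M\ge D'$.
\begin{enumerate}
\item[(F1)] If $|u|\le1$ and $\|u\|_{U^s[M]}\ge1/D$, then $|\E_{z\in[M]}u(z)\overline{\psi(z)}|\ge1/D'$ for some $D'$-nilsequence $\psi$ of degree $s-1$ \cite[Theorem 1.2]{LSS}.
\item[(F2)] A $D$-nilsequence is uniformly within $1/D$ of a sum of at most $D'$ $D'$-nilsequences, each with a vertical frequency of size at most $D'$. Those of frequency zero have smaller step. In step one the summands are multiples of polynomial phases \cite[Appendix A]{Leng}.
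\item[(F3)] Let $\psi$ be a $D$-nilsequence of step $\sigma$ with a vertical frequency $\zeta\ne0$ of size at most $D$, and let $|\E_{z\in[M]}\psi(z)|\ge1/D$. Then there are at most $\dim\mathsf G$ horizontal characters $\eta_j$ of size at most $D'$ such that each $\eta_j\circ\mathsf g$ is $(D',M)$-major, and $\zeta$ vanishes on all commutators $[w_1,\dots,w_\sigma]$ of elements of $\bigcap_j\ker\eta_j$ \cite[Theorem 4]{Leng}.
\item[(F4)] If $\sigma\ge2$ and characters as in the conclusion of (F3) exist, then on $[\pm CM]$ the sequence $\psi$ is uniformly within $1/D$ of a sum of at most $D'$ $D'$-nilsequences of step at most $\sigma-1$.
\end{enumerate}
Fact (F4) is the usual consequence of the factorization $\mathsf g=\varepsilon\mathsf g'\gamma$, with $\varepsilon$ smooth, $\gamma$ rational and $\mathsf g'$ taking values in $\bigcap_j\ker\eta_j$; see \cite[Section 5]{LSS}. One freezes $\gamma\Lambda$ on residue classes, and $\varepsilon$ by a Lipschitz partition of unity. The cutoffs used for this are nilsequences of step one.

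\subsection{Variation}\
\medskip

Let $\chi$ be a smooth function supported in $[-1,1]$ and equal to $1$ near $0$. Let $(M_j)$ be lacunary, let $\rho\in\T$, and put $m_j(\xi)=\chi(M_j(\xi-\rho))$. Denote by $\mathbf V^\nu$ the $\nu$-variation of a sequence plus its supremum. For $2<\nu\le3$,
\begin{equation}\label{var}
\|\mathbf V^\nu(m_j(T)f:j\ge1)\|_2\ll(\nu-2)^{-1}\|f\|_2 .
\end{equation}
For ergodic averages this is Bourgain's inequality \cite[Section 3]{B89}. The modulation by $\rho$ is absorbed by a product with a rotation. The multipliers $m_j$ differ from those of the modulated ergodic averages by a sequence with bounded square sum.

\section{The averaging operator}

Fix $b:\G\to\mathbb C$ with $|b|\le1$, and define
$$\R G(w)=\E_{n\in[N]}\,b(T^{-n}w)\,G(S^{p(n)}T^{-n}w).$$
This is a contraction on $L^2(\G)$, and
\begin{equation}\label{dual}
\langle\R G,F\rangle=V^{-1}\sum_wb(w)A_N(\overline F,G)(w).
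\end{equation}
Put $b_h=\overline b\cdot(b\circ T^{-h})$ and $g_h=G\circ T^{-h}$. Since $S^yT^{-h}(a,i)=T^{-h}(a+ys_h,i)$, we have
\begin{equation}\label{RR}
\R^*\R G(a,i)=\frac1{N^2}\sum_{|h|<N}\sum_{n\in I_h}b_h(a-p(n)e_0,i)\,g_h(a-p(n)e_0+p(n+h)s_h,i).
\end{equation}

\begin{lem}\label{kernel}
There is $k=O(1)$ such that $\|(\R^*\R)^kG\|_\infty\ll\|G\|_1$.
\end{lem}

\begin{proof}
Iterating \eqref{RR} gives $|(\R^*\R)^kG(w)|\le\E|G(\gamma w)|$, where
$$\gamma=T^{-H_k}\sum_{j=1}^k\big(p(n_j+h_j)s_{H_j}-p(n_j)s_{H_{j-1}}\big),\qquad H_j=h_1+\dots+h_j,$$
and the $2k$ numbers $n_j$, $n_j+h_j$ are independent and uniform in $[N]$. It suffices to show that $\gamma$ takes each value with probability $O(1/V)$.

For $\xi\in\T^{r+1}$ write $\xi(h)=\xi\cdot s_h$, and put
$$m(\xi)=\max_{|H|\le kN}\frac1{N^2}\sum_{|h|<N}\Big|\sum_{n\in I_h}e\big(\xi(H+h)p(n+h)-\xi(H)p(n)\big)\Big|\le1 .$$
The value of $H_k$ determines $h_k$ from the other $h_j$. So, by Fourier inversion, each probability is at most $N^{-1}\int m^{k-1}$.

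Suppose that $m(\xi)\ge\d$ and $N\ge\d^{-C}$. By Lemma \ref{WV}(1), for some $H$ and $\gg\d N$ values of $h$ the polynomial in $n$ above is $(\d^{-C},N)$-major. Its two top coefficients are
$$\alpha\big(\xi(H+h)-\xi(H)\big),\qquad \alpha'\big(\xi(H+h)-\xi(H)\big)+\alpha dh\,\xi(H+h).$$
Hence, for one $q\le\d^{-C}$ and at least $\d^CN$ values of $h$,
$$\|qh\,\xi(H+h)\|\le\d^{-C}N^{1-d}.$$
Apply Lemma \ref{WV}(2) to this polynomial in $h$, and translate by $H$. We obtain $q'\le\d^{-C}$ with $\|q'\xi_j\|\ll_k\d^{-C}N^{-d-j}$ for $0\le j\le r$.

Thus $\{m\ge\d\}$ has measure $O_k(\d^{-C}N/V)$, where $C$ does not depend on $k$. After increasing $C$, this bound is trivial for the remaining values of $\d$. Taking $k>C+1$ gives $\int m^{k-1}\ll N/V$.
\end{proof}

\section{Gowers norms along $S$}

\subsection{Concatenation}

\begin{lem}\label{conc}
Let $M\ge N\ge\d^{-C}$. Let $\A_0$ and $\B=\prod_{j=1}^k\Z/L_j\Z$ be subgroups of $\A$, where $k=O(1)$ and $L_j\asymp MN^j$. Fix an integer $c\ne0$ and put $v_h=c\big(\binom h1,\dots,\binom hk\big)\in\B$. Let $|u|\le1$. Suppose that for at least $\d N$ integers $|h|<N$ there is $M_h\in[\d M,M]$ with
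$$\|u\|_{\A_0^m,(v_h[\pm M_h])^m}\ge\d.$$
Then $\|u\|_{\A_0^m,\B^{m'}}\ge\d^C$ for some $m'=O(1)$.
\end{lem}

\begin{proof}
By \eqref{ind} we may argue with the functions $\Delta_{\mathbf k}u$, $\mathbf k\in\A_0^m$, and omit $\A_0$. Let $I$ be the set of admissible $h$, and let $\lambda_h$ be the uniform measure on $v_h[\pm M_h]$, viewed in $\Z^k$.

Suppose that $\E_{h\in I}|\widehat\lambda_h(\xi)|^2\ge\ep$. Then $\|\xi\cdot v_h\|\ll1/(\ep\d M)$ for $\gg\ep\d N$ values of $h$. By Lemma \ref{WV}(2), such $\xi$ form a set of measure at most $(\ep\d)^{-C}/|\B|$. As before, this is trivial when $N$ is too small for the lemma. So for a large enough bounded power of two $l$,
$$\E_{h_1,\dots,h_l\in I}\sum_a(\lambda_{h_1}*\dots*\lambda_{h_l})(a)^2=\int\big(\E_{h\in I}|\widehat\lambda_h|^2\big)^l\le\d^{-C}/|\B|.$$
Reduction to $\B$ is $O(1)$-to-one on the supports of these convolutions.

Now apply Theorem \ref{K2} with this $l$. By Markov's inequality there is a tuple $(h_j)$ for which $\|u\|_{(E_J^m)_J}\ge\d^C$ and every $E_J$ satisfies the hypothesis of \eqref{cmp} with $K=\d^{-C}$. Use \eqref{cmp} in each direction.
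\end{proof}

\subsection{Removing the commutator directions}\
\medskip

Call a function on $\G$ {\em $D$-structured} if its restriction to each $S$-line is a $D$-nilsequence.

\begin{prop}\label{gowers}
Let $G$ be local with $|G|\le1$ and $\|\R^*\R G\|_2\ge\d$. Put $D=\exp(\log^C(1/\d))$ and suppose that $N\ge D$. Then $|\langle\R^*\R G,\psi\rangle|\ge1/D$ for some $D$-structured $\psi$.
\end{prop}

\begin{proof}
Let $\A=\prod_{j=0}^r\Z/L_j\Z$ with $L_j\asymp N^{d+j}$. Put $\A_0=\langle e_0\rangle$ and $\A_1=\langle e_1,\dots,e_r\rangle$. By a {\em dual function} we mean a function on $\A$ of the form
$$\Gamma=\frac1{N^2}\sum_{|h|<N}\sum_{n\in I_h}\Gamma_{h,n},$$
where
$$\Gamma_{h,n}(a)=b_h(a-p(n)e_0)\,g_h(a-p(n)e_0+p(n+h)s_h)$$
and $b_h,g_h$ are arbitrary functions bounded by $1$. Take the ratios $L_j/N^{d+j}$ large enough that no wrap-around occurs. Then, by \eqref{RR}, each slice $\R^*\R G(\cdot,i)$ is a dual function.

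\medskip
\noindent{\bf Step 1.} {\em Let $\Gamma$ be a dual function, $|u|\le1$ and $|\E_a\Gamma(a)u(a)|\ge\d$. Then $\|u\|_{\A_0^m,\A_1^m}\ge\d^C$ for some $m=O(1)$. If $u$ is $\A_1$-invariant, then $\|u\|_{\A_0^m}\ge\d^C$.}
\medskip

For $\gg\d N$ values of $h$ we have $K=|I_h|\gg\d N$ and
\begin{equation}\label{abel}
|\E_a\E_{n\in I_h}\,b_h(a)\,u(a+p(n)e_0)\,g_h(a+p(n+h)s_h)|\gg\d.
\end{equation}
Translate $I_h$ to $[K]$ and apply Theorem \ref{K1} with $l=d$. The resulting directions are $\alpha e_0[\pm K^d]$ and $\alpha(s_h-e_0)[\pm K^d]$. By \eqref{cmp} we may replace the first by $\A_0$. Lemma \ref{conc}, with $M=N^d$ and $\B=\A_1$, replaces the second by $\A_1$.

If $u$ is $\A_1$-invariant, we may write $u(a+p(n)s_h)$ in place of $u(a+p(n)e_0)$ in \eqref{abel}. The two polynomials now have the same leading coefficient, and we apply Theorem \ref{K1} with $l=d-1$. The directions are $\alpha s_h[\pm K^d]$ and $\alpha dh\,s_h[\pm K^{d-1}]$. They act on $u$ in the same way as $\alpha e_0[\pm K^d]$ and $\alpha dh\,e_0[\pm K^{d-1}]$. Conclude by \eqref{cmp} and Lemma \ref{conc}, with $M=N^{d-1}$ and $\B=\A_0$.

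\medskip
\noindent{\bf Step 2.} {\em Let $\Gamma$ be a dual function and let $i,j\ge1$ be bounded. If $\|\Gamma\|_{\A_0^i,\A_1^j}\ge\d$, then $\|\Gamma\|_{\A_0^{i+m},\A_1^{j-1}}\ge\d^C$.}
\medskip

Let $\mathbf k=(k_1,\dots,k_s)$ range over $\A_0^i\times\A_1^{j-1}$, and put
$$u_{\mathbf k}(a)=\E_{a'\in\A_1}\Delta_{\mathbf k}\Gamma(a+a').$$
The hypothesis says that $\E_{\mathbf k}\E_a\Delta_{\mathbf k}\Gamma(a)\overline{u_{\mathbf k}(a)}\ge\d^C$.

Every factor of $\Delta_{\mathbf k}\Gamma(a)$ except $\Gamma(a+k_1+\dots+k_s)$ is independent of some coordinate of $\mathbf k$. Expand this one factor as an average of the $\Gamma_{h,n}$, and apply \eqref{CS} for fixed $a,h,n$. We get
$$\E_{\mathbf k^0,\mathbf k^1}\E_a\,\Gamma_{\mathbf k^0,\mathbf k^1}(a)\overline{U_{\mathbf k^0,\mathbf k^1}(a)}\ge\d^C,\qquad U_{\mathbf k^0,\mathbf k^1}=\prod_\omega\mathcal C^{|\omega|}u_{\mathbf k^\omega},$$
where $\Gamma_{\mathbf k^0,\mathbf k^1}$ is the average over $(h,n)$ of $\prod_\omega\mathcal C^{|\omega|}\Gamma_{h,n}(\cdot+k_1^{\omega_1}+\dots+k_s^{\omega_s})$. This is again a dual function, and $U_{\mathbf k^0,\mathbf k^1}$ is $\A_1$-invariant. By Step 1 we can fix $\mathbf k^1$ so that
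$$\E_{\mathbf k}\|U_{\mathbf k,\mathbf k^1}\|_{\A_0^m}\ge\d^C.$$

Write $U_{\mathbf k,\mathbf k^1}=u_{\mathbf k}c_{\mathbf k}$. Here $c_{\mathbf k}$ is a product of $\A_1$-invariant functions bounded by $1$, each independent of some coordinate of $\mathbf k$. So $U_{\mathbf k,\mathbf k^1}$ is an average of translates of $c_{\mathbf k}\Delta_{\mathbf k}\Gamma$. The triangle inequality gives
$$\E_{\mathbf l\in\A_0^m}\E_a\E_{\mathbf k}\,\Delta_{\mathbf l}(c_{\mathbf k}\Delta_{\mathbf k}\Gamma)(a)=\E_{\mathbf k}\|c_{\mathbf k}\Delta_{\mathbf k}\Gamma\|_{\A_0^m}^{2^m}\ge\d^C.$$
For fixed $\mathbf l$ and $a$, apply \eqref{CS} with $\Phi(\mathbf k)=\Delta_{\mathbf l}\Gamma(a+k_1+\dots+k_s)$. The result is the assertion of Step 2.

\medskip
\noindent{\bf Step 3.} {\em Conclusion.}
\medskip

At least $\d^CN$ of the slices $\Gamma$ satisfy $\E_a|\Gamma(a)|^2\ge\d^C$. For these, apply Step 1 with $u=\overline\Gamma$, and then apply Step 2 $m$ times. This gives $\|\Gamma\|_{\A_0^s}\ge\d^C$ with $s=O(1)$.

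Hence $\R^*\R G$ has $U^s$ norm at least $\d^C$ on at least $\d^CV/N^d$ of the $S$-lines. On each of them choose a nilsequence by (F1), and rotate it so that the correlation is positive. Put $\psi=0$ on the other lines.
\end{proof}

\section{From nilsequences to major arcs}

This section does not use condition (N), except through the geometry of the boxes.

\subsection{Sequences with many origins}

\begin{lem}\label{poly}
Let $N\ge D^C$, and let $Q$ and $Q_h$ be real polynomials of bounded degree. Suppose that $Q(p(n))+Q_h(p(n+h))$ is $(D,N)$-major for at least $N/D$ integers $|h|<N$. Then $Q$ is $(D^C,N^d)$-major.
\end{lem}

\begin{proof}
We use induction on a common bound $k$ for the degrees. Let $\beta$ and $\beta_h$ be the coefficients of degree $k\ge1$. Since $d\ge2$, the lower terms do not affect the coefficients of $n^{kd}$ and $n^{kd-1}$. These coefficients are
$$\alpha^k(\beta+\beta_h),\qquad k\alpha^{k-1}\alpha'(\beta+\beta_h)+kd\alpha^kh\beta_h .$$
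So for one $q\ll D$ and at least $N/D^2$ values of $h$,
$$\|q(\beta+\beta_h)\|\ll DN^{-kd},\qquad \|qh\beta\|\ll DN^{1-kd}.$$
By Lemma \ref{WV}(2), $\beta z^k$ is $(D^C,N^d)$-major. Hence so is $\beta_hz^k$. It follows that $\beta p(n)^k$ and $\beta_hp(n+h)^k$ are $(D^C,N)$-major. Subtract these terms and apply the inductive hypothesis.
\end{proof}

\begin{lem}\label{origin}
Let $N\ge D'$, and let $F:\Z\to\mathbb C$ be supported in $[\pm CN]$ with $\sum|F|^2\le DN$. Suppose that for at least $N/D$ integers $x$ there is a $D$-nilsequence $\psi_x$ with
\begin{equation}\label{corr}
|\E_{n\in[N]}F(x+n)\psi_x(p(n))|\ge1/D.
\end{equation}
Then $|\sum_nF(n)e(-\xi n)|\ge N/D'$ for some $\xi\in\M(D',N)$.
\end{lem}

\begin{proof}
We use induction on a common bound $\sigma$ for the steps. By (F2) and the pigeonhole principle, we may replace $D$ by $D'$ and assume that each $\psi_x$ has a vertical frequency $\zeta_x$ of size at most $D'$. If $\sigma=1$, we may assume that $\psi_x=e(Q_x)$.

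Multiply the averages in \eqref{corr} by unimodular constants to make them positive. Sum over $x$, and apply the Cauchy--Schwarz inequality to remove $F$. We find at least $N/D'$ values of $x$ such that
\begin{equation}\label{TT}
\Big|\sum_{n\in I_h}\psi_x(p(n))\overline{\psi_{x-h}(p(n+h))}\Big|\ge N/D'
\end{equation}
for at least $N/D'$ values of $h$. Fix such an $x$, and write $\psi_x(z)=\Psi(\mathsf g(z)\Lambda)$ with group $\mathsf G$.

Let $\sigma\ge2$. If $\zeta_x=0$, then $\psi_x$ already has smaller step. Otherwise, the summand in \eqref{TT} is a $D'$-nilsequence on the product of the two nilmanifolds. Its degree is bounded, and its vertical frequency $(\zeta_x,-\zeta_{x-h})$ is nonzero. So (F3) provides horizontal characters $(\eta_j,\eta_j')$ of the product.

There are at most $D'$ possibilities for the list $(\eta_j)$. We may therefore assume that it is the same for at least $N/D'$ values of $h$. By Lemma \ref{poly}, each $\eta_j\circ\mathsf g$ is $(D',N^d)$-major. The joint kernel in the product contains $(\bigcap_j\ker\eta_j)\times\{1\}$. Hence $\zeta_x$ vanishes on the commutators $[w_1,\dots,w_\sigma]$ of elements of $\bigcap_j\ker\eta_j$.

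By (F4), with $M=N^d$, we can replace $\psi_x$ in \eqref{corr} by a nilsequence of smaller step, at the cost of replacing $D$ by $D'$. This holds for at least $N/D'$ values of $x$, so the inductive hypothesis applies.

Let $\sigma=1$. By \eqref{TT}, Lemma \ref{WV}(1) and Lemma \ref{poly}, the polynomial $Q_x$ is $(D',N^d)$-major. So $Q_x\circ p$ is $(D',N)$-major. Split $[N]$ into at most $D'$ progressions, with a common difference $q\le D'$, on which $e(Q_x\circ p)$ is nearly constant. Then \eqref{corr} gives a progression $P$ of difference $q$ with $|\sum_PF|\ge N/D'$.

Write this sum as $\int\widehat F\,\overline{\widehat{1_P}}$. The frequencies with $\|q\xi\|>K/N$ contribute $O(N\sqrt{D/K})$. Taking $K$ to be a large enough quantity of the form $D'$ proves the lemma.
\end{proof}

\subsection{Passing between $T$-lines and $S$-lines}\
\medskip

For a local function $F$ and a line $\ell$, let $\widehat F_\ell$ be the Fourier transform of the restriction of $F$ to $\ell$. Define
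$$[F]_{T,D}=\frac1V\sum_{T\text{-lines }\ell}\ \sup_{\M(D,N)}|\widehat F_\ell|,\qquad [G]_{S,D}=\frac1V\sum_{S\text{-lines }\ell}\ \sup_{\M(D,N^d)}|\widehat G_\ell|.$$
Note that $[G]_{S,D}=\langle G,\psi\rangle$ for a function $\psi$ which is a linear phase on each $S$-line.

\begin{prop}\label{lines}
Let $F,G$ be local with $\|F\|_2,\|G\|_2\le1$, and let $N\ge D'$.
\begin{enumerate}
\item If $\psi$ is $D$-structured and $|\langle\R^*F,\psi\rangle|\ge1/D$, then $[F]_{T,D'}\ge1/D'$.
\item If $[\R G]_{T,D}\ge1/D$, then $[G]_{S,D'}\ge1/D'$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{dual}, $\|A_N(\overline F,\psi)\|_1\ge1/D$. On a $T$-line $\ell$, the function $A_N(\overline F,\psi)$ is supported on $O(N)$ points. It is bounded there by $D(N^{-1}\sum_\ell|F|^2)^{1/2}$. So the lines with $\sum_\ell|F|^2>D^CN$ contribute at most $1/(2D)$.

Hence at least $D^{-C}V/N$ lines satisfy the hypothesis of Lemma \ref{origin}, with $D^C$ in place of $D$. Apply that lemma on each of them.

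(2) By \eqref{dual} there are frequencies $\xi_w\in\M(D,N)$ with
$$V^{-1}\sum_w|\E_{n\in[N]}e(-\xi_wn)G(S^{p(n)}w)|\ge1/D.$$
Round the $\xi_w$ to a net of $D^C$ points. We get one $\xi$ such that $G'=\E_ne(-\xi n)\,G\circ S^{p(n)}$ satisfies $\|G'\|_1\ge D^{-C}$.

On each $S$-line, $G'$ is obtained from $G$ by the multiplier $\E_ne(\theta p(n)-\xi n)$. By Lemma \ref{WV}(1), applied to the leading coefficient, this multiplier is at most $\ep$ outside $\M(\ep^{-C},N^d)$. That set has measure at most $\ep^{-C}N^{-d}$. The Cauchy--Schwarz inequality and Plancherel's theorem give
$$\sum_\ell|G'|\ll\ep N^{d/2}\Big(\sum_\ell|G|^2\Big)^{1/2}+\ep^{-C}\sup_{\M(\ep^{-C},N^d)}|\widehat G_\ell|.$$
Sum over the $O(V/N^d)$ lines, and take $\ep$ to be a large negative power of $D$.
\end{proof}

\section{Proof of Theorem \ref{weyl}}

\subsection{The local inequality}

\begin{prop}\label{local}
Let $F,G$ be local, $D=\exp(\log^C(1/\d))$ and $N\ge D$. Then
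$$\|A_N(F,G)\|_1\le\d\|F\|_2\|G\|_2+D\min\big([F]_{T,D}\|G\|_2,\ \|F\|_2[G]_{S,D}\big).$$
\end{prop}

\begin{proof}
We first show that if $G$ is local, $\|G\|_2\le1$ and $\|\R G\|_2\ge\d$, then $[G]_{S,D}\ge1/D$.

Put $G_j=(\R^*\R)^jG$. The spectral theorem gives $\d^{2j}\le\|G_j\|_2\le1$. With $k$ as in Lemma \ref{kernel}, we have $\|G_k\|_\infty\ll1$. By Proposition \ref{gowers}, $G_{k+1}$ has correlation at least $1/D$ with a $D$-structured function.

Suppose that $G_{j+1}=\R^*(\R G_j)$ has such a correlation. The two parts of Proposition \ref{lines} give in turn $[\R G_j]_{T,D'}\ge1/D'$ and $[G_j]_{S,D'}\ge1/D'$. In particular, $G_j$ has correlation at least $1/D'$ with a $D'$-structured function. After $k+1$ such steps we reach $G_0=G$. Enlarging $C$ proves the first assertion.

Now let $\|F\|_2=\|G\|_2=1$ and $\|A_N(F,G)\|_1\ge\d$. By \eqref{dual} we can choose $b$ with $\langle\R G,\overline F\rangle\ge\d$. Then $\|\R G\|_2\ge\d$, so $[G]_{S,D}\ge1/D$.

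The function $\widetilde G=\R^*\overline F$ satisfies $\|\R\widetilde G\|_2\ge\|\widetilde G\|_2^2\ge\d^2$. The first assertion, followed by Proposition \ref{lines}(1), gives $[F]_{T,D'}\ge1/D'$. Since $\|A_N(F,G)\|_1\le1$, the inequality follows after enlarging $C$.
\end{proof}

\subsection{Transference}\
\medskip

We may assume that $t$ is large. Take $D=2^{t/8}$. This corresponds to $\d\le\exp(-t^c)$ in Proposition \ref{local}.

For $x\in X$ and $w\in\G$, put $F_x(w)=F(wx)1_{\mathsf B(C)}(w)$, and define $G_x$ in the same way. If $C$ is large, then
$$A_N(F,G)(wx)=A_N(F_x,G_x)(w)\qquad\text{for }w\in\mathsf B(1).$$
Integrate Proposition \ref{local} over $x$. In the case $1_{\M(2^t,N)}(T)F=0$, it remains to prove that $\|[F_x]_{T,D}\|_{L^2(\mu)}\ll D^{-2}\|F\|_2$.

By Minkowski's inequality it suffices to show, for intervals $I$ of length $O(N)$, that
$$\Big\|\sup_{\xi\in\M(D,N)}\Big|\frac1N\sum_{n\in I}e(-\xi n)T^nF\Big|\Big\|_2\ll D^{-2}\|F\|_2 .$$
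Restrict $\xi$ to a net of spacing $D^{-2}/N$ in $\M(D,N)$. This costs $O(D^{-2}\|F\|_2)$, and the net has $O(D^5)$ points. Each of them is at distance at least $2^{t-1}/N$ from the spectrum of $F$. So each contributes $O(2^{-t}\|F\|_2)=O(D^{-8}\|F\|_2)$.

The argument for $G$ is the same, with $S$ and $N^d$ in place of $T$ and $N$. \hfill$\square$

\section{Proof of Theorem \ref{main}}

Let $|f|,|g|\le1$. Fix $\lambda>1$ and put $\D=\{\lfloor\lambda^j\rfloor:j\ge1\}$. Constants may now depend on $\lambda$. Write $\ep_t=\exp(-t^c)$, with $c<1$ as in Theorem \ref{weyl}, and put
$$f_{N,t}=1_{\M(2^t,N)}(T)f,\qquad g_{N,t}=1_{\M(2^t,N^d)}(S)g.$$
Let $\Q_t\subset\T$ be the set of fractions with denominator at most $2^t$. For vectors $w,z$ indexed by fractions, define
$$B_t(w,z)=\sum_{\rho,\rho'\in\Q_t}\mathfrak G(\rho,\rho')w_\rho z_{\rho'},\qquad \mathfrak G(\rho,\rho')=\lim_{N\to\infty}\E_{n\in[N]}e(\rho n+\rho'p(n)).$$

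\subsection{Comparing consecutive levels}

\begin{prop}\label{level}
Let $t$ be large, and let $N$ range over the elements of $\D$ with $N\ge2^{t^2}$. Then
\begin{gather}
\big\|\sup_N|A_N(f_{N,t+1},g_{N,t+1})-A_N(f_{N,t},g_{N,t})|\big\|_1\ll t^6\ep_t,\label{l1}\\
\big\|\limsup_N|A_N(f_{N,t},g_{N,t})-B_t(\mathbf f,\mathbf g)|\big\|_1\ll2^{-t},\label{l2}
\end{gather}
where $\mathbf f_\rho=1_{\{\rho\}}(T)f$ and $\mathbf g_\rho=1_{\{\rho\}}(S)g$.
\end{prop}

\begin{proof}
Put $H=2^{20t}$. Vectors are indexed by $\Q_{t+1}$, which has at most $2^{2t+2}$ elements, and they carry the Euclidean norm.

\medskip
\noindent{\bf Step 1.} {\em Separating the lowest frequencies.}
\medskip

Let $u_{N,\rho}$ be obtained from $f$ by the $T$-multiplier $\chi(HN(\xi-\rho))$. Let $v_{N,\rho}$ be obtained from $g$ by the $S$-multiplier $\chi(HN^d(\xi-\rho))$. These functions are $O(1)$ pointwise, and
\begin{equation}\label{bern}
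|T^nu_{N,\rho}-e(\rho n)u_{N,\rho}|\ll\frac{|n|}{HN},\qquad |S^nv_{N,\rho}-e(\rho n)v_{N,\rho}|\ll\frac{|n|}{HN^d}.
\end{equation}

For $l\in\{t,t+1\}$ the arcs forming $\M(2^l,N)$ are disjoint. So we can write
$$f_{N,l}=\sum_{\rho\in\Q_l}u_{N,\rho}+f'_{N,l},\qquad f'_{N,l}=\sum_{\rho\in\Q_l}u^l_{N,\rho},$$
where the multiplier of $u^l_{N,\rho}$ is supported on $(HN)^{-1}\ll\|\xi-\rho\|\le2^l/N$. Define $g'_{N,l}$ and $v^l_{N,\rho}$ in the same way. Each $\xi$ lies in these supports for $O(t)$ values of $N$. Hence
\begin{equation}\label{sq}
\sum_{N,\rho}\|u^l_{N,\rho}\|_2^2+\sum_{N,\rho}\|v^l_{N,\rho}\|_2^2\ll t.
\end{equation}

Put
$$\Phi_N(\beta)=\int_0^1e(\beta Ny)\,dy,\qquad \Psi_N(\beta)=\int_0^1e(\beta p(Ny))\,dy.$$
Let $\tilde u^l_{N,\rho}$ be obtained from $u^l_{N,\rho}$ by the $T$-multiplier $\Phi_N(\xi-\rho)$. Let $\tilde v^l_{N,\rho}$ be obtained from $v^l_{N,\rho}$ by the $S$-multiplier $\Psi_N(\xi-\rho)$. Splitting $n$ into residue classes gives
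\begin{align*}
\E_ne((\rho+\beta)n+\rho'p(n))&=\mathfrak G(\rho,\rho')\Phi_N(\beta)+O(2^{3t}/N)&&(|\beta|\le2^l/N),\\
\E_ne(\rho n+(\rho'+\beta)p(n))&=\mathfrak G(\rho,\rho')\Psi_N(\beta)+O(2^{3t}/N)&&(|\beta|\le2^l/N^d).
\end{align*}
Together with \eqref{bern}, this yields
\begin{multline}\label{split}
A_N(f_{N,l},g_{N,l})=A_N(f'_{N,l},g'_{N,l})+B_l(u_N,v_N)\\+B_l(\tilde u^l_N,v_N)+B_l(u_N,\tilde v^l_N)+\mathcal E_{N,l}.
\end{multline}
For each pair $(\rho,\rho')$, the error in the term $u_Nv_N$ is $O(1/H)$ pointwise. The errors in the two mixed terms have $L^2$ norms $O(\|u^l_{N,\rho}\|_2/H)$ and $O(\|v^l_{N,\rho'}\|_2/H)$. By \eqref{sq}, it follows that $\|\sup_N|\mathcal E_{N,l}|\|_1\ll2^{-t}$.

We can now prove \eqref{l2}. By \eqref{sq}, the first term on the right of \eqref{split} has summable $L^1$ norms, and the two mixed terms have square summable $L^2$ norms. So all three tend to zero almost everywhere. By \eqref{var} and the spectral theorem, $u_N\to\mathbf f$ and $v_N\to\mathbf g$ almost everywhere.

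\medskip
\noindent{\bf Step 2.} {\em A bound for $B_l$ on approximate eigenfunctions.}
\medskip

Put $\kappa=H^{-4d}$. Call a vector of functions $w$ {\em $T$-coherent} if
$$\|Tw_\rho-e(\rho)w_\rho\|_2\le\kappa\|w_\rho\|_2\qquad\text{for every }\rho,$$
and define $S$-coherence in the same way. Let $B'=B_{t+1}-B_t$. We claim that if $w$ is $T$-coherent and $z$ is $S$-coherent, then
\begin{equation}\label{single}
\|B_l(w,z)\|_1\ll\|w\|_2\|z\|_2,\qquad \|B'(w,z)\|_1\ll\ep_t\|w\|_2\|z\|_2 .
\end{equation}

Project each $w_\rho$ and $z_\rho$ to the spectral interval of radius $\kappa^{1/2}$ about $\rho$. This changes them by a relative amount $O(\kappa^{1/2})$ in $L^2$, which is negligible. The components of each vector are now orthogonal, and
$$\Big\|B_l(w,z)-A_H\Big(\sum_{\rho\in\Q_l}w_\rho,\sum_{\rho\in\Q_l}z_\rho\Big)\Big\|_1\ll2^{4t}H^{-1}\|w\|_2\|z\|_2 .$$
This gives the first bound in \eqref{single}. In $B'$, one of the two fractions always lies outside $\Q_t$. The corresponding components have no spectrum in $\M(2^t,H)$. So Theorem \ref{weyl}, at scale $H$, gives the second bound.

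Say that a family $(w_N)$ has {\em $T$-size at most $Y$} if there is a sequence of vectors $w^\beta$ with the following properties:
\begin{itemize}
\item all finite linear combinations of the $w^\beta$ are $T$-coherent;
\item $\sum_\beta\|w^\beta\|_2^2\le Y^2$;
\item at almost every point, each $w_N$ is a convex combination of the $w^\beta$.
\end{itemize}
Define $S$-size similarly. Suppose that $(w_N)$ has $T$-size at most $Y$, and that $(z_N)$ has $S$-size at most $Z$, witnessed by vectors $z^\gamma$. For $B=B_l$ or $B=B'$,
$$\sup_N|B(w_N,z_N)|\le\Big(\sum_{\beta,\gamma}|B(w^\beta,z^\gamma)|^2\Big)^{1/2}.$$
Apply \eqref{single} to $\sum\pm w^\beta$ and $\sum\pm z^\gamma$ with independent random signs. Khintchine's inequality gives
\begin{equation}\label{MZ}
\big\|\sup_N|B_l(w_N,z_N)|\big\|_1\ll YZ,\qquad \big\|\sup_N|B'(w_N,z_N)|\big\|_1\ll\ep_tYZ.
\end{equation}

\medskip
\noindent{\bf Step 3.} {\em Up to negligible errors, $(u_N)$ has $T$-size $O(t^3)$ and $(v_N)$ has $S$-size $O(t^3)$.}
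\medskip

Put $\nu=2+1/t$ and $W=\mathbf V^\nu(u_N)$. The component $u_{N,\rho}$ depends only on the spectral projection of $f$ to the interval of radius $2^{-3t}$ about $\rho$, and these projections are orthogonal. So \eqref{var} and Minkowski's inequality give $\|W\|_2\ll t$.

Fix $x$. For $0\le j\le20t$, choose greedily, in increasing order of $N$, a $2^{-j}W(x)$-net of the set $\{u_N(x)\}$. It has at most $1+2^{j\nu}\ll4^j$ points. By a {\em link} we mean either a point of the $0$-th net, or a point of the $j$-th net minus a nearest point of the $(j-1)$-st net. Then each $u_N(x)$ is within $W(x)/H$ of a sum of $20t+1$ links. The squared norms of all the links add up to $O(tW(x)^2)$. Enumerate the links measurably as $w^\beta(x)$, filling the list with zeros.

To make the links coherent, put $L=4\kappa^{-2}$ and pass to $X\times(\Z/L\Z)^2$ with
$$T(x,i,j)=(Tx,i+1,j),\qquad S(x,i,j)=(Sx,i,j+1).$$
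This is again an action of $\G$, so Step 2 applies to it with the same constants. For a vector $w$ on $X$, define
$$w^\sharp_\rho(x,i,j)=e(\rho i)\,w_\rho(T^{-i}x),\qquad 0\le i<L.$$
The identity $Tw^\sharp_\rho=e(\rho)w^\sharp_\rho$ fails only when $i=L-1$. So every $w^\sharp$ is $T$-coherent. Since $N\ge2^{t^2}$, \eqref{bern} gives $|u_N^\sharp-u_N|\ll1/H$.

Use the vectors $(20t+1)(w^\beta)^\sharp$. They show that $(u_N)$ differs from a family of $T$-size $O(t^3)$ by an error whose supremum over $N$ has $L^2$ norm $O(t/H)$. The same argument applies to $(v_N)$. Since $|B(w,z)|\le2^{2t+2}|w||z|$ pointwise, these errors contribute $O(2^{-t})$ to the estimates below.

\medskip
\noindent{\bf Step 4.} {\em Proof of \eqref{l1}.}
\medskip

Subtract \eqref{split} for $l=t$ from \eqref{split} for $l=t+1$. Apart from the errors, three kinds of terms occur.

First, there is
$$A_N(f'_{N,t+1}-f'_{N,t},\,g'_{N,t+1})+A_N(f'_{N,t},\,g'_{N,t+1}-g'_{N,t}).$$
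The two differences have no spectrum in $\M(2^t,N)$ and $\M(2^t,N^d)$ respectively. By Theorem \ref{weyl}, the Cauchy--Schwarz inequality and \eqref{sq}, the $L^1$ norms of these terms add up to $O(t\ep_t)$.

Second, there are $B'(u_N,v_N)$, $B'(\tilde u_N^{t+1},v_N)$ and $B'(u_N,\tilde v_N^{t+1})$. The components of $\tilde u^l_N$ and $\tilde v^l_N$ have spectrum within $2^{t+1}/N$ of their fractions, so their linear combinations are coherent. These two families are therefore their own witnesses, and by \eqref{sq} they have size $O(t^{1/2})$. By Step 3 and \eqref{MZ}, the contribution is $O(t^6\ep_t)$.

Third, there are $B_t(\tilde u_N^{t+1}-\tilde u_N^t,v_N)$ and $B_t(u_N,\tilde v_N^{t+1}-\tilde v_N^t)$. For $\rho\in\Q_t$, the multipliers of the two differences are supported where $N\|\xi-\rho\|\asymp2^t$ and $N^d\|\xi-\rho\|\asymp2^t$ respectively. There $\Phi_N$ and $\Psi_N$ are $O(2^{-t/d})$, by van der Corput's lemma. So the differences have size $O(2^{-t/d})$, and \eqref{MZ} bounds the contribution by $O(t^32^{-t/d})$.

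This proves \eqref{l1}.
\end{proof}

\subsection{Conclusion of the proof}\label{ss-end}\
\medskip

Put $t(N)=\lfloor\sqrt{\log_2N}\rfloor$. By Theorem \ref{weyl},
$$\sum_{N\in\D}\|A_N(f,g)-A_N(f_{N,t(N)},g_{N,t(N)})\|_1\ll\sum_{N\in\D}\ep_{t(N)}<\infty.$$
Telescope from level $t$ to level $t(N)$, and use Proposition \ref{level}. This gives
$$\Big\|\limsup_{N\in\D}|A_N(f,g)-B_t(\mathbf f,\mathbf g)|\Big\|_1\ll2^{-t}+\sum_{l\ge t}l^6\ep_l,$$
and the right side tends to zero as $t\to\infty$. Hence $B_t(\mathbf f,\mathbf g)$ converges in $L^1$, and $A_N(f,g)$ converges almost everywhere along $\D$ to the same limit.

This limit does not depend on $\lambda$. It vanishes if $f\perp\mathcal K_{\rm rat}(T)$ or $g\perp\mathcal K_{\rm rat}(S)$. Since $|A_N-A_{N'}|\le2(N'-N)/N$ for $N\le N'$, letting $\lambda\to1$ along a sequence gives convergence along all integers.

Finally, let $p$ be any integral polynomial of degree $d\ge2$. For each residue $j$, the polynomial $p(d!\,n+j)-p(j)$ has integer coefficients. The pair $(T^{d!},S)$ satisfies (N), and $\mathcal K_{\rm rat}(T^{d!})=\mathcal K_{\rm rat}(T)$. Apply the case already proved to $T^jf$ and $S^{p(j)}g$, and average over $j$. \hfill$\square$

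\begin{proof}[Proof of Corollary \ref{rec}]
The density exists by Theorem \ref{main}. Let $U'$ be the set of points of $U$ where it is zero. By dominated convergence,
$$\E_{n\in[N]}\,\mu(U'\cap T^{-n}U'\cap S^{-p(n)}U')\le\int_{U'}A_N(1_U,1_U)\,d\mu\to0.$$
If $\mu(U')>0$, then the left side has positive lower limit, by Leibman's multiple recurrence theorem for nilpotent groups \cite{L98}. So $\mu(U')=0$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{K1}}

We use the following case of \cite[Theorem 1.6]{KKL}. Let $\mathbf P_1,\mathbf P_2$ be fixed $\Z^k$-valued polynomials of degree $d$, and suppose that $\mathbf P_1-\mathbf P_2$ has degree $l\ge1$. Let $\mathbf v$ and $\mathbf v'$ be the leading coefficients of $\mathbf P_1$ and $\mathbf P_1-\mathbf P_2$. Let $f_0,f_1,f_2$ be bounded by $1$ and supported in a cube of side $O(K^d)$, where $K\ge\d^{-C}$. If
$$\Big|\sum_{\mathbf x}\E_{n\in[K]}f_0(\mathbf x)f_1(\mathbf x+\mathbf P_1(n))f_2(\mathbf x+\mathbf P_2(n))\Big|\ge\d K^{dk},$$
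then the box norm of $f_1$ along $(\mathbf v[\pm K^d])^m,(\mathbf v'[\pm K^l])^m$ is at least $\d^C$. Here the sum over $\mathbf x$ in the box norm is normalized by $K^{dk}$.

In Theorem \ref{K1} we may assume that $\beta_{1,0}=\beta_{2,0}=0$, after translating $u$ and $g$. Take $k=2d$ and a basis $\mathbf e_i,\mathbf e_i'$, $1\le i\le d$, of $\Z^k$. Put
$$\mathbf P_1(n)=\sum_{i=1}^dn^i\mathbf e_i,\qquad \mathbf P_2(n)=\sum_{i\le l}n^i\mathbf e_i'+\sum_{i>l}n^i\mathbf e_i.$$
Let $\pi:\Z^k\to\A$ be the homomorphism with $\pi\mathbf e_i=\beta_{1,i}$ and $\pi\mathbf e_i'=\beta_{2,i}$. Then $\pi\mathbf P_j=P_j$.

Let $0\le\phi\le1$ be a smooth bump function at scale $K^d$, equal to $1$ on $[2K^d]^k$. For a proportion at least $\d/2$ of the points $a\in\A$, the functions
$$b(a+\pi\mathbf x)1_{[K^d]^k}(\mathbf x),\qquad u(a+\pi\mathbf x)\phi(\mathbf x),\qquad g(a+\pi\mathbf x)\phi(\mathbf x)$$
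satisfy the quoted hypothesis with $\d/2$ in place of $\d$.

Average the conclusion over $a$. We find that $u\otimes\phi$ has box norm at least $\d^C$ on $\A\times(\Z/L\Z)^k$, along the multiples of $(\pi\mathbf v,\mathbf v)$ and $(\pi\mathbf v',\mathbf v')$. Here $L\asymp K^d$ is large enough to prevent wrap-around.

The Fourier coefficients of $\phi$ have $\ell^1$ norm $O(1)$. A box norm with at least two directions is unchanged by multiplication by a character. The triangle inequality therefore gives $\|u\|_{E^m,E'^m}\ge\d^C$. \hfill$\square$

\end{document}
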